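# A short proof of Heath-Brown's bound for the cubic Weyl sum, and removal of the *abc* hypothesis

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Put $e(x)=\exp(2\pi ix)$ and $S(\alpha,N)=\sum_{n\le N}e(\alpha n^3)$. For a real quadratic irrational $\alpha$, Weyl's inequality gives $S(\alpha,N)\ll N^{3/4+\varepsilon}$. Heath-Brown [7, Theorem 1] proved the following improvement.

**Theorem A.** *Assume the abc conjecture. For every real quadratic irrational $\alpha$ and every $\varepsilon>0$,*
$$S(\alpha,N)\ll_{\alpha,\varepsilon}N^{5/7+\varepsilon}.$$

His proof approximates $\alpha$ by a fraction with smooth denominator, completes the sum, differences twice, and completes again. It uses the Loxton–Vaughan bound for complete cubic sums. It ends with a correlation of four such sums, which is a three-variable exponential sum. This is estimated by a theorem of Bombieri and Sperber resting on Deligne's work. (He remarks, without details, that a reduction to Weil's theorem is possible.) The *abc* conjecture enters because this last sum is treated only for squarefree moduli.

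Wu and Xi [11] have since developed a general $\ell$-adic theory of such arguments for squarefree moduli. I know of no simpler proof of Theorem A in the literature, and the bound is still quoted as conditional in [8] and [12].

**What is new.** Sections 2–4 give a short, complete proof of Theorem A. We difference *before* completing. The first complete sum is then a quadratic Gauss sum, which is evaluated exactly. What remains is an explicit sum in one variable, and one more differencing step with Weil's bound finishes the proof. Complete cubic sums, their correlations, and the theorems of Loxton–Vaughan, Bombieri–Sperber and Deligne are not needed.

The final sum is simple enough to be estimated modulo prime powers too. Section 5, which is not needed for Theorem A, does this and proves a stronger result that appears to be new.

**Theorem B.** *The bound of Theorem A holds unconditionally.*

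**Credit.** The use of Pell denominators, and the sizes of the factors into which we split them, come from [7]. Symmetric differencing, and the averaging device at the end of Lemma 6, appear in Heath-Brown's quartic paper [8]. Enflo [4] observed that Weyl differencing and Gauss sums lead from cubic sums to the mixed sums (2) below; see Kerr's account [9]. Lemma 3 is an instance of the standard $q$-van der Corput argument [5, 6], and [2] treats general mixed sums to smooth moduli. All our lemmas are proved in full. We do not use or reprove the auxiliary three-factor estimate [7, Theorem 2].

## 2. Tools

Write $e_s(x)=e(x/s)$, let $\bar h$ be the inverse of an integer $h$ to the relevant modulus, and let $(\frac hs)$ be the Jacobi symbol. A term containing a vanishing character is zero. For $y\ge1$, an integer is *$y$-smooth* if its prime factors are at most $y$.

The value of $\varepsilon$ may change from line to line. We use the divisor bound freely, including its consequences $O(1)^{\omega(w)}\ll w^\varepsilon$ and $\sum_{1\le k\le L}(k,w)\ll Lw^\varepsilon$. We quote two classical facts about exponential sums.

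**Gauss** [1, §1.5]. If $s$ is odd and $(b,s)=1$, then
$$\sum_{x \bmod s}e_s(bx^2+lx)=\gamma_s\Big(\frac bs\Big)e_s(-\overline{4b}\,l^2),$$
where $\gamma_s$ depends only on $s$ and $|\gamma_s|=s^{1/2}$.

**Weil** [10]; see also [3]. Let $p$ be an odd prime and $\chi$ the Legendre symbol or the principal character mod $p$. Let $0\ne P\in\mathbb F_p[x]$ and $R\in\mathbb F_p(x)$ have bounded degrees. Then, omitting poles of $R$,
$$\sum_{x\bmod p}\chi(P(x))e_p(R(x))\ll p^{1/2},$$
provided that either (i) $\chi$ is the Legendre symbol and $P$ has a simple root, or (ii) $R$ is nonconstant.

We also use completion. If $F$ has odd period $s$, put $\widehat F(t)=\sum_{x\bmod s}F(x)e_s(tx)$. For an interval $I$ of $|I|$ integers,
$$\sum_{m\in I}F(m)=\frac1s\sum_{|t|<s/2}\widehat F(t)\sum_{m\in I}e_s(-tm),
\qquad \sum_{m\in I}e_s(-tm)\ll\min\Big(|I|,\frac s{|t|}\Big).\tag{1}$$
If $F=\prod_{p^n\|s}F_p$, where $F_p$ has period $p^n$, the Chinese remainder theorem gives $\widehat F(t)=\prod\widehat{F_p}(c_pt)$. Here $c_p$ is the inverse of $s/p^n$ mod $p^n$.

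**Lemma 1.** *Let $u,X$ be positive integers, let $|F|,|G|\le1$, and let $G$ have period $u$. Then*
$$\Big|\sum_{n=1}^XG(n)F(n)\Big|^2\le 2uX+4u\,\Big|\sum_{1\le h\le X/(2u)}\ \sum_{uh<m\le X-uh}F(m+uh)\overline{F(m-uh)}\Big|.$$

*Proof.* Split the sum into classes mod $2u$. By Cauchy's inequality the left side is at most $2u\sum F(n)\overline{F(n')}$, summed over $1\le n,n'\le X$ with $n\equiv n'\pmod{2u}$. Write $n=m+uh$ and $n'=m-uh$, and pair $h$ with $-h$. ∎

## 3. The exponential sum estimates

Let $M(s,A,H)$ be the maximum, over integers $B,C$ and $0\le H'\le H$, of the absolute value of
$$\sum_{1\le h\le H'}\Big(\frac hs\Big)e_s(Ah^3+B\bar h+Ch).\tag{2}$$

**Lemma 2.** *Let $(a,q)=1$, $r\mid q$ and $(r,6)=1$. For positive integers $X\le q^{2/3}$,*
$$|S(a/q,X)|^2\ll\frac qr\Big(q^{2/3}+\sum_{s\mid r}E_s\Big),\qquad
E_s=\frac{q^{2/3}+s\log 2s}{s^{1/2}}\,M\big(s,\,2a(q/s)^2,\,sq^{-1/3}\big).$$

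*Proof.* Apply Lemma 1 with $u=q/r$, $G=1$ and $F(n)=e_q(an^3)$. Group the terms according to $s=r/(h,r)$, and replace $h$ by $(r/s)h$. The shift becomes $Uh$, where $U=q/s$ and $(h,s)=1$. Since
$$(m+Uh)^3-(m-Uh)^3=6Uhm^2+2U^3h^3,$$
the group belonging to $s$ is
$$T_s=\sum_{\substack{1\le h\le X/(2U)\\(h,s)=1}}\ \sum_{Uh<m\le X-Uh}e_s(6ahm^2+2aU^2h^3).$$
It suffices to show that $T_s\ll E_s$. Completing the sum over $m$ and using Gauss's formula gives
$$T_s=\frac{\gamma_s}{s}\Big(\frac{6a}s\Big)\sum_{|l|<s/2}\ \sum_{1\le h\le X/(2U)}\Big(\frac hs\Big)e_s\big(2aU^2h^3-\overline{24a}\,l^2\bar h\big)\sum_{Uh<m\le X-Uh}e_s(-lm).$$
Note that $X/U\le sq^{-1/3}$, and write $M$ for the maximum occurring in $E_s$.

For $l=0$, sum over $h$ first. For each $m$ the range of $h$ is an initial interval, so the double sum over $h,m$ has size at most $XM$.

For $l\neq0$, the sum over $m$ equals
$$\frac{e_s(-lUh)-e_s(lUh-lX)}{e_s(l)-1}.$$
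Each term of the numerator merely supplies a linear phase $Ch$, so the double sum is $O(Ms/|l|)$. Summing over $l$ gives $T_s\ll s^{-1/2}(X+s\log 2s)M\le E_s$. ∎

**Lemma 3.** *If $s$ is odd, squarefree and $y$-smooth, and $H\le s^{5/9}$, then for every integer $A$,*
$$M(s,A,H)\ll_\varepsilon (Hy)^{1/2}s^{1/6+\varepsilon}.$$

*Proof.* Multiplying together prime factors one at a time, write $s=vw$ with $s^{1/3}\le v\le ys^{1/3}$. Then
$$\max\big(v,\ w^{1/2},\ Hw^{-1/3}\big)\le ys^{1/3}.\tag{3}$$
The summand in (2) factors as $G(h)F(h)$, where $G$ has period $v$ and
$$F(h)=\Big(\frac hw\Big)e_w\big(\bar v(Ah^3+B\bar h+Ch)\big).$$
Put $\Phi_k(x)=F(x+vk)\overline{F(x-vk)}$. Its Fourier transform mod $w$ is a product, over $p\mid w$, of sums
$$\sum_{x\bmod p}\Big(\frac{x^2-v^2k^2}{p}\Big)e_p(R(x)),$$
with $R$ rational of bounded degree. Such a sum is $O(p^{1/2})$ if $p\nmid k$, by Weil (i), and has size at most $p$ otherwise. Thus $\widehat{\Phi_k}(t)\ll (k,w)^{1/2}w^{1/2+\varepsilon}$. By (1), for $|I|\le H$,
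$$\sum_{m\in I}\Phi_k(m)\ll (k,w)^{1/2}\big(Hw^{-1/2}+w^{1/2}\big)w^\varepsilon.$$
Apply Lemma 1 with $u=v$ and sum over $1\le k\le H/v$. By (3),
$$M(s,A,H)^2\ll vH+H\big(Hw^{-1/2}+w^{1/2}\big)s^\varepsilon\ll Hys^{1/3+\varepsilon}.\qquad∎$$

## 4. Smooth denominators and proof of Theorem A

In this section implied constants may depend on $\alpha$ and $\delta$. The next lemma is essentially Heath-Brown's [7].

**Lemma 4.** *Let $\alpha$ be a real quadratic irrational and $\delta>0$. For every large $N$ there is a reduced fraction $a/q$ with*
$$N^{3/2}\le q\ll N^{3/2},\qquad |\alpha-a/q|\ll q^{-2},$$
*such that every prime power dividing $q$ is at most $q^\delta$. If the abc conjecture holds, then also $\operatorname{rad}(q):=\prod_{p\mid q}p\gg q^{3/4}$.*

*Proof.* Write $\alpha=(b+\sqrt D)/c$ with $b,c,D$ integers. By Pell's equation there is a unit $\eta>1$ of norm $1$ in $\mathbb Z[\sqrt D]$. Put $\eta^n=P_n+Q_n\sqrt D$, so that
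$$P_n^2-DQ_n^2=1,\qquad Q_n=\frac{\eta^n-\eta^{-n}}{2\sqrt D},\qquad \Big|\sqrt D-\frac{P_n}{Q_n}\Big|\le Q_n^{-2}.$$
Fix $m$ with $1+\varphi(2m)<\delta m$; the product of sufficiently many initial primes will do. Let $n=mj$ be the least positive multiple of $m$ with $Q_n\ge N^{3/2}$. Let $a/q$ be $(bQ_n+P_n)/(cQ_n)$ in lowest terms. Since $(P_n,Q_n)=1$, we have $Q_n\mid q\mid cQ_n$. The bounds for $q$ and $|\alpha-a/q|$ follow.

Put $z=\eta^j+\eta^{-j}=2P_j$. Then $q\asymp z^m$ and $Q_j\le z$. Factoring $x^{2m}-1$ at $x=\eta^j$ gives
$$Q_n=Q_j\Psi(z),\qquad \Psi(Z)=\prod_{i=1}^{m-1}\big(Z-2\cos(\pi i/m)\big)\in\mathbb Z[Z].$$
The roots of $\Psi$ are distinct and lie in the field of $2m$-th roots of unity. So its monic irreducible factors $\Psi_\nu$ are distinct and have degree at most $\varphi(2m)$. The greatest common divisor of any two values $\Psi_\nu(z)$ divides a fixed nonzero resultant. Hence every prime power dividing $q$ is $O(z^{1+\varphi(2m)})=o(q^\delta)$.

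Finally, *abc* with exponent $8/7$, applied to $1+DQ_n^2=P_n^2$, gives $P_n^2\ll(P_n\operatorname{rad}(q))^{8/7}$. Therefore $\operatorname{rad}(q)\gg P_n^{3/4}\gg q^{3/4}$. ∎

**Proof of Theorem A.** Let $0<\delta\le1/28$, let $N$ be large, take $a/q$ from Lemma 4, and put $y=q^\delta$. Since $\operatorname{rad}(q)\gg q^{3/4}$, multiplying distinct primes $p\ge5$ one at a time produces a squarefree $r\mid q$ with
$$(r,6)=1,\qquad q^{5/7}\le r\le q^{5/7+\delta}.\tag{4}$$
If $s\mid r$, then $s\le q^{3/4}$, so $sq^{-1/3}\le s^{5/9}$. As $q^{2/3}\le r$, Lemma 3 gives
$$E_s\ll rs^{-1/2}\,(sq^{-1/3}y)^{1/2}s^{1/6}q^\varepsilon\le r^{7/6}y^{1/2}q^{-1/6+\varepsilon}\ll q^{2/3+2\delta}.\tag{5}$$
By Lemma 2, for all $X\le N\le q^{2/3}$,
$$|S(a/q,X)|^2\ll q^{2/7+2/3+3\delta}=q^{20/21+3\delta}.$$
Since $N^3|\alpha-a/q|\ll1$, partial summation gives
$$S(\alpha,N)\ll q^{10/21+3\delta/2}\ll N^{5/7+9\delta/4}.$$
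As $\delta$ can be arbitrarily small, Theorem A follows. ∎

## 5. Removing the *abc* conjecture

The conjecture served only to make $r$ squarefree. We now extend Lemma 3 to other moduli, beginning with the standard stationary phase estimates.

Let $p$ be odd and $n\ge2$. Let $f$ be a quotient of integer polynomials whose denominator at $x_0$ is prime to $p$. Put $J=\sum e_{p^n}(f(x))$, summed over $x\bmod p^n$ with $x\equiv x_0\pmod p$. Then
$$J=0\ \text{ if }p\nmid f'(x_0),\qquad |J|\le p^{n/2}\ \text{ if }p\nmid f''(x_0).\tag{6}$$
For the first claim, the shift $x\mapsto x+p^{n-1}$ multiplies $J$ by $e_p(f'(x_0))$. For the second, write
$$|J|^2=\sum_{z\bmod p^n,\ p\mid z}\ \sum_x e_{p^n}\big(f(x+z)-f(x)\big).$$
For $z\neq0$, the derivative of $(f(x+z)-f(x))/z$ is congruent to $f''(x_0)$ mod $p$. By the first claim the inner sum vanishes unless $p^{n-1}\mid z$. Hence $|J|^2\le p\cdot p^{n-1}$.

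**Lemma 5.** *Let $p\ge5$ be prime, $n\ge1$, and $\chi$ the Legendre symbol or the principal character mod $p$. Let $\lambda,\mu,\kappa$ be integers, with $p\mid\kappa$ if $n\ge3$. Put*
$$g(x)=\lambda x^2+\frac{\mu}{x^2-\kappa^2},\qquad K(t)=\sum_{x\bmod p^n}\chi(x^2-\kappa^2)\,e_{p^n}(g(x)+tx).$$
*There is a nonempty set $\mathcal T$ of at most five integers such that, for all integers $t$,*
$$K(t)\ll n\,p^{n/2}(\lambda,\mu,p^n)^{1/2}\max_{\tau\in\mathcal T}\,\min\big((t-\tau,p^n),\,p^{n/6}\big).$$
*The implied constant is absolute.*

*Proof.* Let $p^j=(\lambda,\mu,p^n)$. If $j=n$ the bound is trivial. If $0<j<n$, then $K(t)$ vanishes unless $p^j\mid t$. In that case it is $p^j$ times the same kind of sum mod $p^{n-j}$, with $\lambda,\mu,t$ divided by $p^j$. On replacing $\mathcal T$ by $p^j\mathcal T$, we may therefore assume $j=0$.

Now the polynomial
$$(g'(x)+t)(x^2-\kappa^2)^2=(2\lambda x+t)(x^2-\kappa^2)^2-2\mu x$$
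is nonzero mod $p$. For $n=1$, Weil (ii) therefore applies. For $n\ge2$, (6) shows that at most five classes mod $p$ contribute to $K(t)$. When $n=2$ each contributes at most $p$. Thus $\mathcal T=\{0\}$ works for $n\le2$.

Let $n\ge3$, so that $p\mid\kappa$ and only $x$ prime to $p$ occur. Then
$$g''(x)\equiv2\lambda+6\mu x^{-4},\qquad g'''(x)\equiv-24\mu x^{-5}\pmod p.$$
So $g''$ has at most four zeros mod $p$. If it has one, then $p\nmid\mu$, so all are simple. By Hensel's lemma each lifts to an integer $\xi$ with $g''(\xi)\equiv0\pmod{p^n}$. Let $\mathcal T$ consist of $0$ and, for each $\xi$, one integer $\tau\equiv-g'(\xi)\pmod{p^n}$.

By (6), a class on which $p\nmid g''$ contributes at most $p^{n/2}$. On the class of $\xi$, put $x=\xi+z$ with $p\mid z$, and $\sigma=t-\tau$. Then
$$g(x)+tx\equiv\text{const}+\sigma z+z^3V(z)\pmod{p^n},$$
where $V$ is a quotient of integer polynomials whose constant terms are both prime to $p$. Put $\Delta=\min((\sigma,p^n),p^{n/6})$. We split the $z$ into at most $n$ sets, each contributing $O(p^{n/2}\Delta)$.

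*The multiples of $p^\nu$, where $\nu=\lceil n/3\rceil$.* Here the phase is linear. The sum vanishes unless $p^{n-\nu}\mid\sigma$. In that case $\Delta=p^{n/6}$, and the sum has size $p^{n-\nu}\le p^{n/2}\Delta$.

*The $z=p^ix$ with $p\nmid x$, for a fixed $i$ with $1\le i<n/3$.* The shift $x\mapsto x+p^{n-3i}$ shows that the sum vanishes unless $p^{2i}\mid\sigma$. In that case, up to a factor of modulus one, it equals
$$p^{2i}\sum_{x\bmod p^{n-3i},\ p\nmid x}e_{p^{n-3i}}(f(x)),\qquad f(x)=\sigma p^{-2i}x+x^3V(p^ix).$$
Mod $p$, the function $f$ is the cubic $\sigma p^{-2i}x+V(0)x^3$. So $f'$ has at most two zeros mod $p$, and $p\nmid f''(x)$ when $p\nmid x$. Use (6) if $n-3i\ge2$, and Weil (ii) if $n-3i=1$. The contribution is
$$\ll p^{2i+(n-3i)/2}=p^{n/2}p^{i/2}\le p^{n/2}\Delta.\qquad∎$$

**Lemma 6.** *If $(s,6)=1$, $s$ is $y$-smooth and $H\le s^{5/9}$, then for every integer $A$,*
$$M(s,A,H)\ll_\varepsilon(A,s)^{1/4}(Hy)^{1/2}s^{1/6+\varepsilon}.$$

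*Proof.* Let $v_0^3$ be the largest cube dividing $s$. Starting from $v_0$ and multiplying by one prime at a time, write $s=vw$ with $v_0\mid v$ and $s^{1/3}\le v\le ys^{1/3}$. Then (3) holds, and $p^3\mid w$ implies $p\mid v$.

Write $s=s_1s_2$, where $s_1$ is the largest divisor of $s$ coprime to $w$. Thus $(s_1,s_2)=1$, $s_1\mid v$ and $w\mid s_2$. The summand in (2) factors as $G(h)F(h)$, where $G$ has period $s_1$ and
$$F(h)=\Big(\frac h{s_2}\Big)e_{s_2}\big(\overline{s_1}(Ah^3+B\bar h+Ch)\big).$$
Put $\kappa=vk$, so that $\kappa/s_2=ks_1/w$. Up to a constant factor of modulus one, $F(x+\kappa)\overline{F(x-\kappa)}$ equals
$$\Phi_k(x)=\Big(\frac{x^2-\kappa^2}{s_2}\Big)e_w\big(6kAx^2-2kB\,\overline{(x^2-\kappa^2)}\big).$$
This has period $w$, because $s_2$ and $w$ have the same prime factors.

Lemma 5 applies to each local factor of $\widehat{\Phi_k}$, with $\lambda=6c_pkA$ and $\mu=-2c_pkB$. By the Chinese remainder theorem there is a set $\mathcal T_k$ of $O(w^\varepsilon)$ integers such that
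$$\widehat{\Phi_k}(t)\ll(kA,w)^{1/2}w^{1/2+\varepsilon}\sum_{\tau\in\mathcal T_k}\min\big((t-\tau,w),w^{1/6}\big).$$
Insert this in (1), and for each $\tau$ group the $t$ according to $d=(t-\tau,w)$. A class mod $d$ contains at most one $t$ with $|t|<d/2$, so
$$\frac{\min(d,w^{1/6})}{w}\sum_{\substack{|t|<w/2\\ t\equiv\tau\ (\mathrm{mod}\ d)}}\min\Big(H,\frac w{|t|}\Big)
\ll\min(d,w^{1/6})\Big(\frac Hw+\frac{\log2w}d\Big)\le Hw^{-5/6}+\log 2w.$$
Hence, for $|I|\le H$,
$$\sum_{m\in I}\Phi_k(m)\ll(A,s)^{1/2}(k,w)^{1/2}\big(Hw^{-1/3}+w^{1/2}\big)w^\varepsilon.$$
As before, Lemma 1 with $u=v$, together with (3), gives $M(s,A,H)^2\ll(A,s)^{1/2}Hys^{1/3+\varepsilon}$. ∎

**Proof of Theorem B.** Take $\delta$, $a/q$ and $y$ as in the proof of Theorem A. Every prime power dividing $q$ is at most $q^\delta$. Multiplying the prime powers $p^n\|q$ with $p\ge5$ one at a time therefore produces $r\mid q$ satisfying (4) and $(r,q/r)=1$. Let $s\mid r$.

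If $s\le q^{2/3}$, the trivial bound $M(s,A,H)\le H$ gives
$$E_s\ll s^{1/2}q^{1/3}\log q\le q^{2/3}\log q.$$

If $s>q^{2/3}$, note that $2aq/r$ is coprime to $s$. So $A=2a(q/s)^2$ satisfies $(A,s)\le(r/s)^2$, and Lemma 6 gives
$$E_s\ll s^{1/2}(r/s)^{1/2}(sq^{-1/3}y)^{1/2}s^{1/6}q^\varepsilon\le r^{7/6}y^{1/2}q^{-1/6+\varepsilon}.$$

In both cases $E_s\ll q^{2/3+2\delta}$, as in (5). The rest of the proof of Theorem A applies unchanged. ∎
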